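# The Lax–Friedrichs scheme for strictly hyperbolic systems: the sharp range of time steps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth strictly hyperbolic system of conservation laws in one space dimension, and all data of small total variation, the classical Lax–Friedrichs scheme converges to the entropy solution when $\Delta t\sim\Delta x^p$ with $1<p<2$. The approximations have uniformly bounded variation and are $L^1$-stable. The statement is false for $p=1$. There is a smooth $2\times2$ system for which, at every fixed CFL number, the scheme converges to an inadmissible shock for some arbitrarily small Riemann data. The positive result gives algebraic error bounds for the Euler equations, and neural network approximations of parametric systems without the curse of dimensionality.

## 1. Introduction

Consider
$$u_t+f(u)_x=0,\qquad u(0,\cdot)=\bar u,\qquad u\in\mathbb R^N,$$
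where $f$ is $C^\infty$ and $f'(0)$ has $N$ distinct real eigenvalues. The Lax–Friedrichs scheme is
$$u^{n+1}_j=\tfrac12(u^n_{j+1}+u^n_{j-1})-\tfrac\lambda2\big(f(u^n_{j+1})-f(u^n_{j-1})\big),\qquad \lambda=\frac{\Delta t}{\Delta x}.\tag{1.1}$$
The points with $n+j$ odd evolve independently of the others, and we keep only those. The cell of $u^n_j$ is $[(j-1)\Delta x,(j+1)\Delta x)$, the initial values are cell averages, and $u^\Delta$ denotes the piecewise constant approximation. The numerical viscosity is $\varepsilon=\Delta x^2/(2\Delta t)$.

The entropy solution is the one given by the following theorem.

**Theorem (Bianchini–Bressan [2]).** For data with small supremum and total variation, $u_t+f(u)_x=\varepsilon u_{xx}$ has a global solution $S^\varepsilon_t\bar u$. Uniformly in $\varepsilon$ and $t$, it has small total variation, is $L^1$-Lipschitz in $\bar u$, and satisfies $\|S^\varepsilon_t\bar u-\bar u\|_{L^1}\le C(t+\sqrt{\varepsilon t})$. As $\varepsilon\to0$ it converges in $L^1_{\rm loc}$ to a weak solution $S_t\bar u$ whose jumps satisfy Liu's condition.

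Liu's condition requires that a shock be no faster than any shock from its left state to an intermediate point of its Hugoniot curve.

### Previous results

De Ryck and Mishra [1] approximate parametric scalar conservation laws by ReLU networks, by emulating (1.1) and using Kuznetsov's error bound. They note that an extension to systems needs a finite volume scheme with a proven convergence rate. For systems, even convergence has been open. The following was known.

- For general systems with small data, convergence holds for the Glimm scheme and front tracking (see [3]), vanishing viscosity [2], the semidiscrete upwind scheme [4] and Jin–Xin relaxation [5]. None of these is a fully discrete conservative scheme.
- The scheme (1.1) converges for special systems: isentropic gas dynamics, along subsequences [6], and systems with straight shock curves [7].
- For general systems there are a posteriori error estimates, conditional on bounds for the computed solution [8].
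- Following Serre [9], Bressan, Jenssen and Baiti [10] showed that at a fixed CFL number, resonance between a shock and the grid can make the total variation arbitrarily large. They left open whether such schemes nevertheless converge. Bressan's survey [3, §3] also lists this as open.

### New results

**Theorem 1.** There are $\delta_0,C>0$, depending only on $f$, with the following property. Fix $1<p<2$ and $c,T>0$. Let $\Delta t=c\,\Delta x^p$ with $\Delta x\le\Delta_0(f,p,c,T)$. For all data $\bar u,\bar v$ with $\|\cdot\|_\infty+\mathrm{TV}\le\delta_0$ and all $t\le T$,
$$\mathrm{TV}\,u^\Delta(t)\le C\,\mathrm{TV}\,\bar u,\qquad \|u^\Delta(t)-v^\Delta(t)\|_{L^1}\le C\|\bar u-\bar v\|_{L^1},\tag{1.2}$$
$$\|u^\Delta(t)-S^\varepsilon_t\bar u\|_{L^1}\le C(\varepsilon+\lambda^2t).\tag{1.3}$$
In particular, $u^\Delta(t)\to S_t\bar u$ in $L^1_{\rm loc}$.

Neither genuine nonlinearity nor the existence of an entropy is assumed.

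**Theorem 2.** There is a $C^\infty$ flux on $\mathbb R^2$, with one eigenvalue in $[-\frac1{100},\frac1{100}]$ and the other equal to $1$, with the following property. For every fixed $\lambda\in(0,1)$ and every $\delta>0$, there are Riemann data for which $|u^\Delta|\le\delta$ and $u^\Delta$ converges in $L^2_{\rm loc}$ to a single shock that violates Liu's condition. In particular, $u^\Delta$ does not converge to $S_t\bar u$.

For $p<1$ the CFL condition fails, and for $p\ge2$ the numerical viscosity does not vanish. So $1<p<2$ is exactly the range in which the scheme converges for all systems.

In the index $(j+n+1)/2$, the scheme (1.1) is the upwind Godunov scheme for the flux $(u+\lambda f(u))/2$. Theorem 2 therefore disproves convergence of that scheme as well. Nonclassical limits were previously known for schemes designed to balance diffusion and dispersion [11].

**Corollary 3.** Suppose each field is genuinely nonlinear or linearly degenerate, as for the Euler equations. Let the data have sufficiently small supremum and total variation.

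(a) If $\Delta t=\Delta x^{10/9}$, then $\|u^\Delta(T)-S_T\bar u\|_{L^1}=O(\Delta x^{2/9})$. If all fields are genuinely nonlinear and $\Delta t=\Delta x^{6/5}$, the error is $O(\Delta x^{2/5}|\log\Delta x|)$.

(b) Let the data depend affinely on $y\in[0,1]^d$, as in a truncated Karhunen–Loève expansion. For $0<\eta<1$ there is a ReLU network with $O(d\eta^{-5}+\eta^{-11})$ weights that maps $y$ to cell values approximating $S_T\bar u(\cdot,y)$ on a given bounded interval. Its $L^1$ error is at most $\eta$ for every $y$, and the implied constant is independent of $d$.

Convergence at a fixed CFL number for genuinely nonlinear or linearly degenerate fields is not settled here, since the system in Theorem 2 is outside that class. The exponents in Corollary 3 are not claimed to be optimal.

**Method.** As in [2], we use that $u_x$ and $u_t$ both solve the linearized equation and are parallel on travelling waves. We do not use a center manifold, which is the tool that fails for discrete schemes. Instead we diagonalize the linearized scheme up to an error controlled by nonlocal wedge products of its solutions. A single weighted version of the area and transversal functionals of [2] controls those products. Theorem 2 feeds the resonance of [9, 10] back into the shock that generates it.

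## 2. Preliminaries for Theorem 1

Divide $t$ and $x$ by $\varepsilon$. The mesh sizes become $h=2\lambda$ and $k=h^2/2$. Put
$$MF(x)=\frac{F(x+h)+F(x-h)}2,\qquad DF(x)=\frac{F(x+h)-F(x-h)}{2h}.$$
The scheme and its linearization are
$$u(t+k)=Mu-kDf(u),\qquad z(t+k)=\mathcal Sz:=Mz-kD(Az),\quad A=f'(u).$$
Write $\|z\|_1=2h\sum_x|z(x)|$, so that $\mathrm{TV}\,u=\|Du\|_1$. Modify $f$ away from $0$ so that all its derivatives are bounded.

Since $p>1$, we can fix an integer $K$ with $T/\varepsilon\le h^{1-K}$ for small $h$.

**Conventions.** Constants in $\lesssim$ depend only on $f$ and on the order of the derivative being estimated. Constants that depend on $K$ always come with a spare positive power of $h$, and are absorbed by taking $h$ small. The notation $O(h^\infty)$ means $O(h^r)$ for every $r$.

We argue by continuation. Let $\delta$ be small depending on $f$, let $h\le\delta$, and assume
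$$\|u(t)\|_\infty+\mathrm{TV}\,u(t)\le\delta\qquad\text{for }t\le T',\quad\text{where }T'\le h^{1-K}.\tag{2.1}$$
Put $\Theta=\max_{t\le T'}\mathrm{TV}\,u(t)$.

**Lemma 4 (smoothing).** Let $z=Du$, or let $z$ solve the linearized scheme. For grid times with $0\le t-s\le20$ we have $\|z(t)\|_1\lesssim\|z(s)\|_1$. If also $t-s\ge\frac12$, then for every $r\ge0$,
$$|D^rz(t,x)|\lesssim 2h\sum_y e^{-2|x-y|}|z(s,y)|.$$

*Proof.* In both cases $z(t+k)=Mz-kD(Bz)$ with $B$ bounded. For $r=0,1$ and $\tau=(n+1)k\le21$, consider the binomial kernel of $D^rM^n$ multiplied by $e^{2|x|}$. Its $\|\cdot\|_1$ norm is $\lesssim\tau^{-r/2}$, and its supremum is $\lesssim\tau^{-(r+1)/2}$.

Duhamel's formula and Gronwall's inequality for the kernel $\tau^{-1/2}$ give the $\ell^1$ bound, with or without the exponential weight. Splitting the Duhamel sum at its midpoint gives the pointwise bound for $r=0$.

The function $D^rz$ solves an equation of the same form, with an extra source that is $D$ applied to products of lower differences. The same argument bounds $D^rz$ by the lower differences on a slightly shorter time interval. Induct on $r$, first for $z=Du$ and then for general $z$. ∎

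In particular, (2.1) holds with $C\delta$ up to time $T'+20$. Define
$$E(t,x)=2h\sum_ye^{-2|x-y|}|Du(s,y)|,$$
where $s$ is the last grid time before $t-2$. Then $\sup_xE+\int E\,dx\lesssim\Theta$.

**Lemma 5 (interpolation).** The grid function $u$ has a smooth extension to $[5,T'+15]\times\mathbb R$ with these properties.

(a) $|\partial^\alpha u|\lesssim E$ for $\alpha\ne0$. The residual $\mathcal R=k^{-1}(u(t+k)-Mu)+Df(u)$ and all its derivatives are $O(h^\infty)E$.

(b) The quantity $|u_t+f(u)_x-u_{xx}|$ is $\lesssim h^2E$. It is also at most $h\sup_{|y-x|\le1}|u_x(t,y)|+h^K$.

(c) Let $z=au_t+bu_x$ with constants $|a|,|b|\le1$. Then $z$ solves the linearized scheme up to $O(h^\infty)E$. Up to an error $h^K$, the value $|z(t,x)|$ is $\lesssim$ the maximum of $|z|$ over grid points within distance $1$. Moreover, for $t\ge6$,
$$|\partial^\alpha z(t,x)|\lesssim\sup_{t-1\le s\le t,\ y\in\mathbb R}e^{-|x-y|}|z(s,y)|+h^K.$$

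*Proof.* Take a Schwartz function $\phi$ whose Fourier transform equals $1$ near $0$, is supported in $(-\frac32\pi,\frac32\pi)$, and has $2\pi$-translates summing to $1$. Interpolation with $\phi$ preserves grid values and reproduces polynomials. Cut $\phi$ off smoothly at distance $1/(4h)$, and normalize so that constants are still reproduced exactly. Other polynomials are then reproduced up to $O(h^\infty)$.

We use two one-dimensional facts. First, bounds on difference quotients give the corresponding bounds on derivatives of the interpolant, as one sees by subtracting a Newton polynomial. Second, suppose a function vanishes on the grid and all its derivatives are bounded by a fixed power of $1/h$ times $E$. By Rolle's theorem it is then $O(h^\infty)E$, together with all its derivatives.

Interpolate first in $x$. Lemma 4 and these facts give (a) for $x$-derivatives at grid times. The scheme then bounds all time differences of all $x$-derivatives. Interpolating in $t$ gives (a).

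The first bound in (b) is Taylor's formula. Expanding further gives
$$u_t=u_{xx}-f(u)_x+h^2(\cdots)+O(h^{K+1}),$$
where the dots stand for finitely many terms, each containing a derivative of $u$. Differentiating this identity and substituting repeatedly removes the time derivatives from those terms. Finally, a high-order difference formula with step $h^{1/(2r)}$ gives
$$|\partial_x^ru_x|\le C_Kh^{-1/2}\sup_{|y-x|\le1}|u_x|+O(h^K).$$
This proves the second bound.

For (c), differentiate $\mathcal R$ to get the equation for $z$. The function $z$ differs from the interpolant of its grid values by $O(h^\infty)$, which gives the bound by grid values. Lemma 4, applied on each translate of the grid, bounds the differences $D^rz$. An $O(h^\infty)$ source is harmless there, because $D$ costs only a factor $1/h$. The equation bounds the time differences, and Taylor's formula expresses derivatives through differences to any order in $h$. ∎

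## 3. Diagonalizing the linearized scheme

Let $\mu_i(u)$ and $l_i(u)$ be the eigenvalues and left eigenvectors of $f'(u)$. Fix $0<\gamma\le\frac1{10}$ so that the $\mu_i(0)$ differ by at least $30\gamma$. Put
$$v=u_x,\qquad w=u_t,\qquad v_i=l_i(u)v.$$

### 3.1 Distance from a travelling wave

Let $Q=(t_Q,x_Q)$ range over the points of $\mathbb Z^2$ with $18\le t_Q\le T'+2$. Let $Q^*$ be the square of half-side $3$ around $Q$, and let $\rho(x)=e^{\gamma|x-x_Q|}$.

Let $\ell,\ell'$ range over the functionals that evaluate one component of $\rho^{-1}z$ or $\rho^{-1}Dz$ at one point of the corresponding grid with $|t-t_Q|\le8$. For bounded grid functions define
$$\|z\|_Q=\max_\ell|\ell(z)|,\qquad [z,z']_Q=\sup_{\ell,\ell'}|\ell(z)\ell'(z')-\ell(z')\ell'(z)|.$$
If $\|z'\|_Q\neq0$, choose $\ell'$ attaining this norm and put $c=\ell'(z)/\ell'(z')$. Then
$$|c|\,\|z'\|_Q\le\|z\|_Q,\qquad \|z'\|_Q\,\|z-cz'\|_Q\le[z,z']_Q.\tag{3.1}$$

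Choose a unit vector $(a,b)$ minimizing $\|aw+bv\|_Q$, and set
$$Y=a\partial_t+b\partial_x,\qquad d=d_Q=\|Yu\|_Q+h^K,\qquad e=e_Q=d+\sup_{|t-t_Q|\le6,\ x\in\mathbb R}\rho^{-3}|v|.$$
Given any $z$, use (3.1) to approximate $v$ and $w$ by multiples of $z$. Some unit combination of these two multiples vanishes. By minimality,
$$d\,\|z\|_Q\le\mathcal D_Q(z):=[z,v]_Q+[z,w]_Q+h^K\|z\|_Q.\tag{3.2}$$

We have $e\lesssim\delta$. Apply Lemma 5(c) to $Yu$ and $v$, then Lemma 5(b), and then Lemma 5(c) to $w$. This gives
$$|\partial^\alpha Yu|\lesssim d\rho\quad(|t-t_Q|\le6),\qquad |\partial^\alpha v|+|\partial^\alpha w|\lesssim e\rho^3\quad(|t-t_Q|\le4).\tag{3.3}$$

Call $Q$ *good* if $e\ge C_*d$, where $C_*$ is a large constant.

**Lemma 6.** If $Q$ is good, then $|a|\gtrsim1$. Moreover, there is $j=j(Q)$ such that $\sigma_Q:=b/a$ satisfies $|\sigma_Q-\mu_j(0)|<2\gamma$, and $|v_j|\gtrsim e$ on $Q^*$.

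*Proof.* Fix $t$ with $|t-t_Q|\le6$, and write $|F|_\theta=\sup_x\rho^{-\theta}|F|$. By Lemma 5(b), the functions $\nu_i=l_i(0)v$ satisfy
$$a\,\partial_x\nu_i=\kappa_i\nu_i+F_i,\qquad \kappa_i=a\mu_i(0)-b,\qquad |F_i|_\theta\lesssim d+\delta|v|_\theta\quad(\theta=1,3).$$
Since $\nu_i$ is bounded, integration from the appropriate end of the line gives
$$(|\kappa_i|-\theta\gamma|a|)\,|\nu_i|_\theta\le|F_i|_\theta.\tag{3.4}$$

Suppose $|\kappa_i|\ge2\gamma|a|$ for all $i$. Then $|\kappa_i|\gtrsim1$, and (3.4) gives $|v|_1\lesssim d$ at every such $t$. This is impossible if $C_*$ is large. Hence $|b/a-\mu_j(0)|<2\gamma$ for some $j$, and $|a|\gtrsim1$.

For $i\ne j$, use (3.4) with $\theta=3$. For $i=j$, integrate from a point $(t,x_1)\in Q^*$; the homogeneous solution grows more slowly than $\rho^2$. Together these give
$$|v(t)|_3\lesssim|v_j(t,x_1)|+d.$$
Since $|Yv|\lesssim d\rho$, we also have $|v(t')|_3\lesssim|v(t)|_3+d$ for $|t'-t_Q|\le6$. Thus $e\lesssim|v_j(t,x_1)|+d$, and the last term can be absorbed. ∎

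### 3.2 Correctors

Let $\mathcal L_iF=k^{-1}(F(t+k)-MF)+D(\mu_i(u)F)$.

**Lemma 7.** There are functions $g_i$, and functions $\psi_i^\sigma$ for $\sigma$ within $2\gamma$ of some $\mu_j(0)$ with $j\ne i$, all independent of $Q$, such that the following holds. If $Q$ is good, then on $Q^*$
$$|\partial^\alpha g_i|+|\partial^\alpha\psi_i^\sigma|+|\partial^\alpha\partial_\sigma\psi_i^\sigma|\lesssim e^2\qquad(|\alpha|\le2),$$
$$\mathcal L_iv_i=Dg_i+O(ed)\quad\text{for all }i,\qquad \mathcal L_i\psi_i^{\sigma_Q}=Dg_i+O(ed)\quad\text{for }i\ne j(Q).$$

*Proof.* Call $F$ *quadratic* if, for all $\alpha$ and $|t-t_Q|\le\frac72$,
$$|\partial^\alpha F|\lesssim e^2\rho^6,\qquad |\partial^\alpha YF|\lesssim ed\rho^7.$$
By (3.3), a product of two derivatives of $u$ at nearby points is quadratic. The class is closed under differentiation, and under multiplication by smooth functions of $u$ and its derivatives. It contains the $O(h^\infty)$ functions, since $e\ge d\ge h^K$.

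Writing $l_i$ for $l_i(u)$, define
$$g_i^0=\frac1k\int_0^k(l_iu_t)(t+s,x)\,ds-\frac1{2k}\int_{-h}^h\operatorname{sgn}(y)\,(l_iu_x)(t,x+y)\,dy+\frac1{2h}\int_{-h}^h(l_if(u)_x)(t,x+y)\,dy.$$
If $l_i$ is frozen at $(t,x)$, this expression equals $l_i\mathcal R$. The difference from the frozen expression is an integral of products of a derivative of $l_i(u)$ and a derivative of $u$ or $f(u)$. Its total weight is bounded, because $h^2=2k$. So $g_i^0$ is quadratic.

The expression $(l_iu_t)_x-(l_iu_x)_t$ is bilinear and antisymmetric in $(u_x,u_t)$. We may therefore replace $u_t$ in it by $Yu/a$, which shows that it is $O(ed)$. Since $l_if(u)_x=\mu_iv_i$, differentiation gives
$$\partial_xg_i^0=\mathcal L_iv_i+O(ed).$$
Let $g_i=P(\partial_x)g_i^0$, where $P(\xi)$ is the Taylor polynomial of degree $K$ in $h$ of $h\xi/\sinh h\xi$. Then $Dg_i=\partial_xg_i^0+O(ed)$, which proves the first identity.

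Next, with $k=h^2/2$, expand in $h$:
$$\frac{h\,(e^{-\sigma k\xi}-\cosh h\xi)}{k\sinh h\xi}=-\sigma-\xi+h^2R(\xi)+O(h^{K+1}).$$
Here $R$ is a polynomial in $\xi,\sigma,h$. For quadratic $F$ and $\sigma=\sigma_Q$, we have $F(t+k,x)=F(t,x-\sigma k)+O(ked)$. Hence
$$\mathcal L_iF=D\big(\mathcal BF+h^2R(\partial_x)F\big)+O(ed),\qquad \mathcal B=\mu_i(u)-\sigma-\partial_x.\tag{3.5}$$

For the values of $\sigma$ in the statement, $|\mu_i(u)-\sigma|\ge20\gamma$. So $\mathcal B$ has an inverse whose kernel is bounded by $e^{-20\gamma|x-y|}$. For $\partial=\partial_t,\partial_x,Y$ we have
$$\partial\mathcal B^{-1}F=\mathcal B^{-1}\big(\partial F-\partial(\mu_i(u))\,\mathcal B^{-1}F\big),$$
so $\mathcal B^{-1}$ preserves quadratic functions. Also $\partial_\sigma\mathcal B^{-1}=\mathcal B^{-2}$. Define
$$\psi_i^\sigma=\sum_{r=0}^K\big(-h^2\mathcal B^{-1}R(\partial_x)\big)^r\mathcal B^{-1}g_i.$$
This function satisfies the stated bounds. Moreover, $(\mathcal B+h^2R)\psi_i^\sigma-g_i$ is $h^{2K+2}$ times a quadratic function. Now apply (3.5). ∎

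### 3.3 The diagonalization

Let $\chi_Q$ be a smooth partition of unity by translates, with $\chi_Q$ supported in the square of half-side $1$ around $Q$. Define
$$\hat l_i=l_i(u)-\sum_{Q\text{ good},\ j(Q)\ne i}\chi_Q\,\frac{\psi_i^{\sigma_Q}}{v_{j(Q)}}\,l_{j(Q)}(u),\qquad \hat\mu_i=\mu_i(u)-\sum_{Q\text{ good},\ j(Q)=i}\chi_Q\,\frac{g_i}{v_i}.$$
By (3.3) and Lemmas 6 and 7, each summand is $O(e_Q)$ in $C^2$. In particular, $\hat l_i=l_i(0)+O(\delta)$ and $\hat\mu_i=\mu_i(0)+O(\delta)$. Put
$$\mathcal P_i\zeta=M\zeta-kD(\hat\mu_i\zeta),\qquad \mathcal E_iz=k^{-1}\big(\hat l_i(t+k)\,\mathcal Sz-\mathcal P_i(\hat l_iz)\big).$$
Say that $Q$ is *near* $(t,x)$ if $|t-t_Q|\le2$ and $|x-x_Q|\le2$.

**Proposition 8.** For every bounded grid function $z$ and $20\le t\le T'$,
$$|\mathcal E_iz(t,x)|\lesssim\sum_{Q\text{ near }(t,x)}\mathcal D_Q(z).$$

*Proof.* Let $\bar e$ be the largest $e_Q$ among the near points. We have $k\mathcal E_iz=\frac12\sum_\pm B(\pm h)z(t,x\pm h)$, where
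$$B(y)=\hat l_i(t+k,x)\big(1-\tfrac y2A(t,x+y)\big)-\big((1-\tfrac y2\hat\mu_i)\hat l_i\big)(t,x+y).$$
Here $B(0)=O(k\bar e)$. Since $\hat l_iA-\hat\mu_i\hat l_i=O(\bar e)$, both $B'$ and $B''$ are $O(\bar e)$. Thus $B(h)+B(-h)=O(h^2\bar e)$ and $B(h)-B(-h)=O(h\bar e)$. It follows that
$$|\mathcal E_iz|\lesssim\bar e\,(|Mz|+|Dz|).\tag{3.6}$$

Let $Q$ be the near point with the largest $d_Q$, and write $d=d_Q$. If a near point $Q'$ is not good, then $|v(t,x)|\lesssim e_{Q'}\lesssim d$. If it is good, then $e_{Q'}$ is comparable to $|v(t,x)|$. For two good near points, (3.3) gives
$$|\sigma_{Q'}-\sigma_{Q''}|\,|v(t,x)|\lesssim d.\tag{3.7}$$

Suppose some near point is not good, or two near points have different families $j$. Then $\bar e\lesssim d$, and the claim follows from (3.6) and (3.2).

Otherwise all near points are good with the same family $j$, and $\bar e\lesssim e_Q\lesssim\|v\|_Q$. We claim that $\mathcal E_iv=O(\bar ed)$.

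For $i=j$, we have $\mathcal E_jv=\mathcal L_jv_j-Dg_j+O(h^\infty)$, and Lemma 7 applies. For $i\ne j$,
$$\mathcal E_iv=\mathcal L_i\big(v_i-\psi_i^{\sigma_Q}\big)-\mathcal L_i\sum_{Q'}\chi_{Q'}\big(\psi_i^{\sigma_{Q'}}-\psi_i^{\sigma_Q}\big)+O(h^\infty).$$
The first term is $O(\bar ed)$ by Lemma 7. The sum is $O(\bar ed)$ in $C^2$, by (3.7) and the bound on $\partial_\sigma\psi_i^\sigma$. This proves the claim.

Finally, apply (3.1) with $z'=v$, and apply (3.6) to $z-cv$:
$$|\mathcal E_iz|\lesssim\bar e\,\|z-cv\|_Q+|c|\,\bar ed\lesssim[z,v]_Q+d\|z\|_Q\lesssim\mathcal D_Q(z).\qquad∎$$

## 4. Proof of Theorem 1

By Lemma 4 we may assume $T'\ge40$. Let $t_0$ be the first grid time $\ge20$.

We consider two kinds of functions $z$. If $z$ is $v$ or $w$, put $Z=\Theta$. If $z$ is an exact $\ell^1$ solution of the linearized scheme, put $Z=\max_{t\le T'}\|z(t)\|_1$. In both cases, Lemmas 4 and 5 show that $\|z(t)\|_1$, $\|Dz(t)\|_1$ and $\sum_{x_Q}\|z\|_Q$ are $\lesssim Z$ at the times considered.

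The components $\hat z_i=\hat l_iz$ satisfy
$$\hat z_i(t+k)=\mathcal P_i\hat z_i+k\phi_i,\qquad \|\phi_i-\mathcal E_iz\|_1=O(h^\infty)Z.$$
The operator $\mathcal P_i$ is a Markov step: it moves mass from $x$ to $x\pm h$ with probabilities $\frac12(1\pm\lambda\hat\mu_i(x))$. Therefore
$$\|z(t)\|_1\lesssim\|z(t_0)\|_1+\Phi[z],\qquad \Phi[z]:=k\sum_{t_0\le t<T'}\sum_i\|\phi_i(t)\|_1.\tag{4.1}$$

For two such functions $z,z'$ define
$$\Omega_{ij}(x,y)=\hat z_i(x)\hat z'_j(y)-\hat z'_i(x)\hat z_j(y),$$
$$I(t)=4h^2\sum_{i,j,x,y}e^{-\gamma|x-y|/2}|\Omega_{ij}(x,y)|,\qquad J[z,z']=k\sum_{t_0\le t<T'}I(t).$$

**Lemma 9.** $J[z,z']\lesssim ZZ'+Z\,\Phi[z']+Z'\,\Phi[z]$.

*Proof.* Use the bounded nonnegative weights
$$\pi_{ii}(r)=1-e^{-\gamma|r|/2},\qquad \pi_{ij}(r)=\int_{\pm r}^\infty\operatorname{sech}(\gamma s/2)\,ds\quad(i\ne j),$$
where $\pm$ is the sign of $\mu_i(0)-\mu_j(0)$. Let
$$\mathcal Q(t)=4h^2\sum_{i,j,x,y}\pi_{ij}(x-y)|\Omega_{ij}(x,y)|.$$

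Apart from the sources, $\Omega_{ij}$ evolves by $\mathcal P_i\otimes\mathcal P_j$. Under this step, $r=x-y\in2h\mathbb Z$ changes by $0$ or $\pm2h$. The change has mean $k(\hat\mu_i(x)-\hat\mu_j(y))$ and second moment $4k+O(k^2)$. In particular, $r$ cannot jump across zero.

Unless $i=j$ and $r=0$, the expected change of $\pi_{ij}(r)$ is therefore
$$k\Big((\hat\mu_i(x)-\hat\mu_j(y))\pi_{ij}'(r)+2\pi_{ij}''(r)+O(h)e^{-\gamma|r|/2}\Big)\le-ck\,e^{-\gamma|r|/2}.$$
For $i\ne j$ the first term dominates. For $i=j$ the second dominates, since the drift is $O(\delta)$. The excluded case contributes nothing, because $\Omega_{ii}(x,x)=0$. Hence
$$\mathcal Q(t+k)-\mathcal Q(t)\le-ckI(t)+Ck\big(Z\|\phi'\|_1+Z'\|\phi\|_1\big).$$
Sum over $t$ and use $\mathcal Q(t_0)\lesssim ZZ'$. ∎

**The sources are controlled by $J$.** Let $s\in[t_Q-10,t_Q-9]$ be a grid time with $s\ge t_0$. For exact solutions, Lemma 4 writes each functional $\ell$ as
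$$\ell(z)=2h\sum_yG_\ell(y)z(s,y),\qquad |G_\ell|\lesssim\rho^{-1}.$$
Since the $\hat l_i$ form a uniformly well-conditioned basis,
$$[z,z']_Q\lesssim4h^2\sum_{i,j,x,y}\rho(x)^{-1}\rho(y)^{-1}|\Omega_{ij}(s;x,y)|.$$
Summing over $x_Q$ gives $\sum_{x_Q}[z,z']_Q\lesssim I(s)$. If $z$ or $z'$ is $v$ or $w$, Duhamel's formula adds an error $O(h^\infty)ZZ'$.

Now average over $s$ and sum over $t_Q$. Use Proposition 8 for $t\ge t_0+12$ and (3.6) for earlier times. Since $h^KT'\le\delta$, we obtain
$$\Phi[z]\lesssim\delta Z+J[z,v]+J[z,w].\tag{4.2}$$

**Proof of (1.2).** Apply (4.2) and Lemma 9 with $z=v$ and $z=w$. Since $\Theta\le\delta$ is small, we can absorb terms and get $\Phi[v]+\Phi[w]\lesssim\delta\Theta$. The same two estimates then give $\Phi[z]\lesssim\delta Z$ for every exact solution.

Lemma 5(a) gives $\mathrm{TV}\,u(t)\le\|v(t)\|_1+Ch\Theta$. Together with Lemma 4, it also gives $\|v(t_0)\|_1\lesssim\mathrm{TV}\,\bar u$. So (4.1) yields
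$$\Theta\lesssim\mathrm{TV}\,\bar u+\delta\Theta,\qquad\text{and hence}\qquad\Theta\lesssim\mathrm{TV}\,\bar u.$$
The limit $u(t,-\infty)$ is constant in time. If $\delta_0$ is small compared with $\delta$, Lemma 4 therefore extends (2.1) by $20$ time units. This closes the continuation argument and proves the total variation bound.

For exact solutions, (4.1) now gives $Z\lesssim\|z(0)\|_1$. Apply this to the $\theta$-derivative of the numerical solution with data $\theta\bar u+(1-\theta)\bar v$, and integrate in $\theta$. This proves the $L^1$ stability.

**Proof of (1.3).** For $t\le t_0$, both the numerical solution and $S^1_t\bar u$ are within $O(1)$ of $\bar u$ in $L^1$. For the numerical solution this follows from Duhamel's formula.

For $t\ge t_0$, the smooth extension is within $O(h)$ of the piecewise constant one in $L^1$. It has small total variation, and by Lemma 5(b) it solves $u_t+f(u)_x=u_{xx}$ with a residual of size $O(h^2)$ in $L^1$. Since $S^1$ is Lipschitz, the curve $s\mapsto S^1_{t-s}u(s)$ has speed $O(h^2)$ in $L^1$. Hence
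$$\|u(t)-S^1_t\bar u\|_{L^1}\lesssim1+h^2t.$$
In the original units this is (1.3). ∎

## 5. Proof of Theorem 2

The notation in this section is independent of Sections 2–4. The state is $(u,w)\in\mathbb R^2$.

**Proposition 10.** Let $m\ge2$ and $\eta>0$. There is a smooth $\Psi$, vanishing for $|u|\ge2$ and with $\|\Psi\|_{C^m}\le\eta$, such that the flux $F=(0,w)+\Psi$ has eigenvalues $\partial_uF_1$ and $1$, and the following holds. For every $\lambda\in[\frac1m,1-\frac1m]$, the scheme with data $(\operatorname{sgn}x,0)$ satisfies $|u|,|w|\le1$ and converges to a single shock violating Liu's condition.

Theorem 2 follows by rescaling. Take $s_m=10^{-m}$ and $\eta=s_m^m$, and use the flux
$$(0,w)+\sum_{m\ge2}s_m\Psi_m\big(u/s_m-5,\ w/s_m\big).$$
The summands have disjoint supports, and the $m$-th has $C^m$ norm at most $s_m$. So the flux is smooth. For large $m$, the states $(4s_m,0)$ and $(6s_m,0)$ are the required Riemann data.

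### The flux

For $|u|\le1$ let
$$F_1=\omega u+g(u)+\beta\,b(u)\frac{w^2}{1+w^2},\qquad F_2=w+\beta\,a(u),$$
$$g=\alpha g_0(u)+\omega(u^2-\omega^2)g_1(u).$$
Extend $F_1$ with a cutoff in $1<|u|<2$. The functions $g_0,g_1,b,a$ are smooth with values in $[0,1]$, and are chosen as follows.

- $g_0$ is even, vanishes for $|u|\le\frac12$, is positive for $\frac12<|u|<1$, and equals $1-|u|$ for $|u|\ge\frac34$.
- $g_1$ is even, equals $1$ for $|u|\le\frac58$, and vanishes for $|u|\ge\frac34$.
- $b$ is even, equals $1$ for $|u|\le\frac18$, and vanishes for $|u|\ge\frac14$.
- Put $r_0=1+\alpha/m$ and $\nu=(r_0-1)/100$. Then $a=1$ when $(1+u)/\nu\in[r_0^{-1/8},r_0^{1/8}]$, and $a=0$ when $(1+u)/\nu\notin[r_0^{-1/4},r_0^{1/4}]$.

Choose $\alpha$ small, then $\beta$, then $\omega$. This gives $\|\Psi\|_{C^m}\le\eta$ and $|\partial_uF_1|\le\frac1{100}$. Since $a$ and $b$ have disjoint supports, the eigenvalues are as stated. Below, the constants $c,C>0$ are independent of $\omega$ and $\lambda$.

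The first Hugoniot curve from $(-1,0)$ is
$$u\mapsto\Big(u,-\frac{\beta a(u)}{1-s(u)}\Big),\qquad\text{with speed }s(u)=\omega+\frac{g(u)}{1+u}.$$
Since $s(0)=\omega-\omega^3<\omega=s(1)$, the shock from $(-1,0)$ to $(1,0)$ violates Liu's condition. We show that the scheme converges to it.

The mechanism is as follows. The jump ought to split into two shocks separating at speed of order $\omega^3$. The left one moves slowly across the grid and emits an oscillation in $w$ of amplitude of order $\omega$. Its square adds a term of order $\omega^2\gg\omega^3$ to the flux between the shocks, which holds them together.

### Step 1: order

Let $\frac14\le|\kappa|\le1$. Then $F_1(\kappa,w)$ does not depend on $w$. So $u^{n+1}_j-\kappa$ is a combination of $u^n_{j\pm1}-\kappa$ with coefficients in $(0,1)$.

It follows by induction that $|u|\le1$, and that $\{j:u^n_j>\kappa\}$ is a right half-line when $\kappa<1$. In particular, $\min(u^n_j,-\frac14)$ is nondecreasing in $j$.

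For $n+j$ even, define the primitive $U$ by
$$U^0_j=|j|,\qquad U^{n+1}_j=\tfrac12(U^n_{j+1}+U^n_{j-1})-\lambda F_1(u^n_j,w^n_j).$$
Then $u^n_j=\frac12(U^n_{j+1}-U^n_{j-1})$. Put
$$\sigma=\lambda\omega,\qquad y=j-\sigma n,\qquad V=U+y,\qquad \tilde V=\min(V,\tfrac16),\qquad G=F_1+\omega.$$
We have
$$V^{n+1}_j=\tfrac12(V^n_{j+1}+V^n_{j-1})-\lambda G^n_j,\qquad 1+u^n_j=\tfrac12(V^n_{j+1}-V^n_{j-1}).$$
Also $|G|\le(1+u)/100$. Hence $V$ is nonnegative, is nondecreasing in $j$, vanishes far to the left, and satisfies
$$V^{n+1}_j\ge\tfrac13V^n_{j+1}\ge\tfrac23(1+u^n_j).\tag{5.1}$$
If $u^n_j\le-\frac34$, and in particular if $V^{n+1}_j<\frac16$, the recursion is linear:
$$V^{n+1}_j=p_+V^n_{j-1}+p_-V^n_{j+1},\qquad p_\pm=\tfrac12\big(1\pm\lambda(\alpha+\omega)\big).\tag{5.2}$$
Let $r=p_+/p_-$. Then $r_0\le r\le1.03$.

### Step 2: $V$ can only decrease slowly

Let $Y^n_j=V^{n+2}_j-V^n_j$. We prove by induction on $n$ that
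$$Y^n_j\ge-12\omega\tilde V^n_j\qquad\text{whenever }u^n_{j-1}\le-\tfrac14.\tag{5.3}$$

We first show $Y^n_j\ge-2\omega$. With $\Delta=u^n_{j+1}-u^n_{j-1}\ge0$,
$$Y^n_j=\tfrac12\Delta-\tfrac\lambda2\big(G^n_{j+1}+G^n_{j-1}+2G^{n+1}_j\big).$$
Suppose $u^n_{j+1}\ge-\frac12$. The three values of $u$ in this formula lie in $[u^n_{j-1},u^n_{j+1}]$. That interval meets $[-\frac12,-\frac14]$, where $|G|\le\omega$. So each $|G|$ is at most $\omega+\Delta/100$, and $Y^n_j\ge-2\omega$.

Suppose instead $u^n_{j+1}<-\frac12$. If $n=0$, then $Y^0_j=0$. If $n>0$, Step 1 gives $u^{n-1}_j,u^{n+1}_j\le-\frac14$, where $G$ depends only on $u$. Subtracting the two recursions shows that $Y^n_j$ is a convex combination of $Y^{n-1}_{j\pm1}$. Again $Y^n_j\ge-2\omega$.

This proves (5.3) if $V^n_j\ge\frac16$. If $V^n_j<\frac16\le V^{n+2}_j$, or if $V^n_j=0$, then (5.3) is trivial. In the remaining case $n>0$, and (5.2) applies at both times. Then
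$$Y^n_j=p_+Y^{n-1}_{j-1}+p_-Y^{n-1}_{j+1}\ge-12\omega V^n_j,$$
which completes the induction.

If $u^n_{j-1}>-\frac14$, then $V^{n+2}_j\ge\frac12$ by (5.1). So at all points,
$$\tilde V^{n+2}_j\ge(1-12\omega)\tilde V^n_j.\tag{5.4}$$

### Step 3: the left front

If $u^n_j\le-\frac34$, applying (5.2) twice and summing gives
$$p_-^2V^n_{j+1}-p_+^2V^n_{j-1}=\sum_{i<j}Y^n_i.\tag{5.5}$$
By (5.3), this implies $V^n_{j+1}\ge r^2V^n_{j-1}-C\omega\sum_{i<j}V^n_i$. Induction on $j$ gives $V^n_{j+1}\ge rV^n_{j-1}$ at all such points. Consequently, at all points,
$$1+u^n_j\ge c\min\big((U+y)^n_{j+1},1\big),\qquad 1-u^n_j\ge c\min\big((U-y)^n_{j-1},1\big).\tag{5.6}$$
The second inequality follows by the reflection $(j,u)\mapsto(-j,-u)$. The arguments so far used neither the sign of the term $\omega u$ nor the equation for $w$.

For even $n$, define the position of the front by
$$X_n=X_{n+1}=\sum_{j\text{ even}}\big(2\cdot\mathbf 1_{j>0}-12\tilde V^n_j\big).$$
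Since $V$ decays geometrically to the left, $X_n$ is within $C$ of the last site where $V^n<\frac16$.

If $a(u^n_j)\ne0$, the ratio bound gives $V^n_{j+1}\in[\nu,\frac1{40}]$. Hence $|j-X_n|\le C$; for odd $n$, use (5.2) as well.

Finally, (5.4) and the geometric decay give, for even $n$,
$$\sum_j\big(\tilde V^n_j-\tilde V^{n+2}_j\big)_+\le C\omega,\qquad X_{n+2}-X_n\le C\omega.\tag{5.7}$$

### Step 4: the source switches on and off

A *window* is a time interval with even endpoints and length $L=2\lceil S/(2\omega)\rceil$, where $S$ is a large constant. Call it *advancing* if $X$ increases by at least $\lambda S/2$ over it.

We claim that every advancing window contains two intervals of length at least $c/\omega$:

- an *active* interval, during which $a(u^n_j)=1$ at one fixed site $j$, at all times of the right parity;
- a *quiet* interval, during which $a(u^n_j)=0$ for all $j$.

Let $s_1=2\nu r^2/(r-r^{-1})$, and let $s$ be $s_1$ or $s_1\sqrt r$. Then $s<\frac1{12}$. If $S$ is large, there is an even site $J$ at which $\tilde V_J$ falls from $\frac16$ to below $s_1/2$ during the window.

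By (5.7) and the net increase of $X$, the variation $\sum_n\sum_j|\tilde V^{n+2}_j-\tilde V^n_j|$ over the even times of the window is at most $C$.

Let $\tau$ be a small constant. After the last even time at which $V_J\ge s$, (5.4) keeps $V_J$ in $[s-\tau,s]$ for $c\tau/\omega$ steps. Split this period into more than $C/\tau$ equal parts. One part has variation at most $\tau$.

On that part, (5.5) at even times and (5.2) at odd times give
$$V^n_j=s\,r^{j-J}+O(\tau)\qquad(J-6\le j\le J).$$
Therefore
$$1+u^n_j=\nu\,(s/s_1)\,r^{j-J+2}+O(\tau)\qquad(J-5\le j<J).$$
If $s=s_1$, the interval is active at the site $J-2$. If $s=s_1\sqrt r$, these values lie on both sides of the support of $a$ and avoid it. By Step 1, the interval is then quiet.

### Step 5: the emitted wave

Write $w^n_j=\frac12(W^n_{j+1}-W^n_{j-1})$ with $W^0=0$. Solving the linear recursion for $W$ gives
$$-W^n_j=\lambda\beta\sum_{i<n}\mathbb E\,a(u^i_{Z_i}).$$
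Here $Z$ is a backward random walk with $Z_{n-1}=j$, and $Z_{i-1}=Z_i\mp1$ with probabilities $\frac12(1\pm\lambda)$.

By (5.7), $\xi_i=X_i-\lambda i$ decreases by at least $\lambda/2$ at each step. Suppose that $|j-\lambda n-\xi_{n_0}|\le C$ for some $n_0$. Then
$$|X_i-\mathbb EZ_i|\ge\tfrac\lambda2|i-n_0|-C.$$
By Hoeffding's inequality,
$$\mathbb P\big(|Z_i-X_i|\le C\big)\le C\exp\Big(-\frac{c\,(i-n_0)^2}{n-i}\Big).\tag{5.8}$$
Restarting the walk at its first visit to the source shows that $|W|\le C\beta$, with $C$ independent of $\beta$. Hence $|w|\le1$.

Now put
$$R=\omega^{-7/4}.$$
Consider an advancing window $[n_1,n_1+L]$ and a later time $n\le n_1+CR$. Let $n_0$ be the midpoint of its quiet or active interval, and choose $j$ with $|j-\lambda n-\xi_{n_0}|\le1$.

Since $R\ll\omega^{-2}$, the sum of (5.8) over the times outside that interval tends to $0$ as $\omega\to0$. In the quiet case, this gives $W^n_j=o(1)$.

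In the active case, with probability $1-o(1)$ the walk is on opposite sides of the active site at the two ends of the interval. It must then visit that site. So $-W^n_j\ge\lambda\beta-o(1)$.

Thus $W^n$ varies by at least $c$ across the strip
$$\xi_{n_1+L}<j-\lambda n<\xi_{n_1},$$
whose width is at most $C/\omega$. Either some $(w^n_j)^2$ in the strip exceeds $\omega$, or Cauchy–Schwarz applies. In both cases,
$$\sum_{j\text{ in the strip}}\min\big((w^n_j)^2,\omega\big)\ge c\,\omega.\tag{5.9}$$
Nonoverlapping windows give disjoint strips.

### Step 6: the shock does not split

Let $\varphi\in C_c^\infty(-1,1)$ be positive on $[-\frac12,\frac12]$, with $\int\varphi^2=1$. Put
$$\chi(y)=\tfrac2R\varphi(y/R)^2,\qquad H_n=\sum_j\chi(j-\sigma n)U^n_j.$$
Then $H_0\le2R$. We claim that $H_n\le11R$ for all $n$.

As long as this holds, $U=O(R)$ on the support of $\chi$, because $U$ is $1$-Lipschitz. Summation by parts and Taylor's formula then give
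$$H_{n+1}-H_n=-\sum_j\Big(\tfrac12\chi'u+\lambda\chi\,(F_1-\omega u)\Big)+O(R^{-2}+\omega^2R^{-1}),\tag{5.10}$$
with $\chi$ and $\chi'$ evaluated at $j-\sigma(n+1)$. In particular, $|H_{n+1}-H_n|\le1$.

Suppose that $10R\le H_n\le11R$. Then $2R\le U\pm y\le CR$ for $|y|\le3R$. By (5.6), we have $|u|\le1-c$ on the support of $\chi$. Also by (5.6), $V$ has slope at least $c$ to the right of the front. Hence
$$-CR\le X_n-\sigma n\le-2R.\tag{5.11}$$

For $|u|\le1-c$, the definition of the flux gives
$$F_1-\omega u\ge c\,\omega u^2+c\min(w^2,\omega)-\omega^3.$$
In (5.10), the term $c\omega u^2$ absorbs $\frac12\chi'u$ at the cost
$$C\omega^{-1}\sum\frac{\chi'^2}{\chi}\le C\omega^{-1}R^{-2}=C\omega^{5/2}.$$
Therefore
$$H_{n+1}-H_n\le C\omega^{5/2}-\frac cR\sum_{|y|\le R/3}\min\big((w^n_j)^2,\omega\big).\tag{5.12}$$

If the claim fails, there is a time interval $I$ on which $10R\le H_n\le11R$ and over which $H$ gains at least $R-2$. By (5.12), $|I|\ge cR\omega^{-5/2}$.

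Divide $I$ into windows. By (5.11), the average gain of $X$ per window is $(1+o(1))\lambda S$. By (5.7), each gain is at most $CS$. So at least $c\omega|I|$ windows are advancing, even after we discard those in the last $CR$ steps.

By (5.11) and $L\ll R$, the strip of each such window lies in $|y|\le R/3$ for at least $cR$ time steps. These steps occur within time $CR$ of the window, so (5.9) applies. Summing (5.12) over $I$ gives
$$R-2\le|I|\,\big(C\omega^{5/2}-c\,\omega^2\big)<0.$$
This contradiction proves the claim.

### Conclusion

We now know that $U\le CR$ near $y=0$ at all times. Also $U=|y|$ far away, and $|u|\le1$. Hence
$$\sum_j|u^n_j-\operatorname{sgn}(j-\sigma n)|\le CR\qquad\text{for all }n.$$

Squaring the recursion for $W$ and using $|W|\le C$ gives
$$\sum_j(W^{n+1}_j)^2\le\sum_j(W^n_j)^2-(1-\lambda^2)\sum_j(w^n_j)^2+C.$$
So $\sum_{i<n}\sum_j(w^i_j)^2\le Cn$.

The grid values do not depend on $\Delta x$. In physical units, the numerical solution therefore differs from $(\operatorname{sgn}(x-\omega t),0)$ by $O(\sqrt{\Delta x})$ in $L^2([0,T]\times\mathbb R)$. This proves Proposition 10 and Theorem 2. ∎

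## 6. Proof of Corollary 3

For data of small total variation, $\|S^\varepsilon_t\bar u-S_t\bar u\|_{L^1}$ is at most $C(1+t)\sqrt\varepsilon\,|\log\varepsilon|$ when all fields are genuinely nonlinear [12]. It is at most $C(1+t)\varepsilon^{1/4}$ when each field is genuinely nonlinear or linearly degenerate [13]. Together with (1.3), this gives (a).

For (b), we emulate the scheme as in [1]. Take $\Delta x$ to be a small multiple of $\eta^{9/2}$, and $\Delta t=\Delta x^{10/9}\sim\eta^5$. The numerical domain of dependence of the interval contains $O(\eta^{-5})$ initial cells and $O(\eta^{-10})$ grid points. Each initial value is affine in $y$.

Since $f$ is $C^\infty$, Yarotsky's theorem [14] approximates it near $0$ to accuracy $\theta$ by a ReLU network of size $O(\theta^{-s})$, for any fixed $s>0$. Take $\theta=\Delta x^4$ and $s=1/18$, which gives size $O(\eta^{-1})$. Use this network in place of $f$ inside the domain of dependence.

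By the stability estimate in (1.2), applied from each time level, the accumulated $L^1$ error is $O(\theta\,\Delta x/\Delta t^2)$. This changes the supremum and the total variation by at most $O(\theta/\Delta t^2)=o(1)$. By induction, the perturbed solution therefore stays in the class where (1.2) applies. Part (a) now gives accuracy $\eta$, and the total size is $O(d\eta^{-5}+\eta^{-11})$. ∎
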